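\documentclass[a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsthm,amsmath,amssymb}
\usepackage{enumerate}
\usepackage{hyperref}

\renewcommand\P{\mathcal{P}}
\newcommand\C{\mathcal{C}}
\newcommand\I{\mathcal{I}}
\newcommand\Z{\mathbb{Z}}
\newcommand\T{\mathbb{T}}
\newcommand\E{\mathbf{E}}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\re}{Re}
\newcommand{\free}[1]{\ensuremath{#1}\textnormal{\textsc{-free}}}
\newcommand{\sfree}[1]{\ensuremath{#1}\textnormal{\textsc{-subgraph-free}}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{claim}{Claim}
\newcommand\resetClaimCounter{\setcounter{claim}{0}}

\title{Three-connected cores are very hard to test}
\author{Claude}
\date{Autonomous unpublished manuscript}

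\begin{document}
\maketitle

\begin{abstract}
  We prove that the removal lemma for a graph~$H$ has no quasi-polynomial bound
  if the core of~$H$ has a $3$-connected subgraph.
  A sample that detects being $\epsilon$-far from $H$-free must then have
  $\exp(\exp(c\sqrt{\ln(1/\epsilon)}))$ vertices, whether or not the copies of~$H$
  are required to be induced.
  This applies to the Petersen graph and to $3$-chromatic graphs of arbitrarily large
  odd girth.
  The same bound holds for a class of chordal graphs defined by one additional
  forbidden induced subgraph, and our construction for this class
  answers a question of Gishboliner and Shapira.
\end{abstract}

\section*{Introduction}

Let~$\P$ be a hereditary class of graphs.
A graph with~$n$ vertices is \emph{$\epsilon$-far} from~$\P$ if it differs in at
least~$\epsilon n^2$ pairs from every member of~$\P$ with the same vertex set,
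and \emph{$\epsilon$-close} to~$\P$ otherwise.
Let~$m_\P(\epsilon)$ be the least~$m$ such that, in every graph with at least~$m$
vertices that is $\epsilon$-far from~$\P$, a uniformly random set of~$m$ vertices
induces a graph outside~$\P$ with probability at least~$\frac12$.
Alon and Shapira~\cite{AlonS08} proved that this number is always finite.
The class is \emph{easily testable} if~$m_\P(\epsilon)$ is bounded by a polynomial
in~$1/\epsilon$.
We write \sfree{H} for the class of graphs with no copy of~$H$, and \free{H} for
the class of graphs with no induced copy of~$H$.
For these two classes, estimating~$m_\P$ amounts to estimating the constant in the
removal lemma and in the induced removal lemma.

Few such classes are easily testable.
Alon~\cite{Alon02} showed that \sfree{H} is easily testable exactly when~$H$ is bipartite.
Alon and Shapira~\cite{AlonS06} showed that \free{H} is not easily testable unless~$H$ or
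its complement is~$C_4$ or a path on at most four vertices.
On the positive side, cographs~\cite{AlonF15} and chordal graphs~\cite{Joannis19} are easily
testable.

Much less is known about how hard the other classes are.
The upper bounds of Fox~\cite{Fox11} for \sfree{H} and of Conlon and Fox~\cite{ConlonF12}
for \free{H} are towers of exponentials whose height grows with~$1/\epsilon$.
The lower bounds of~\cite{Alon02,AlonS06} follow Ruzsa and Szemer\'edi~\cite{RuzsaS78}
in using Behrend's sets without arithmetic progressions~\cite{Behrend46}.
They have the quasi-polynomial form~$(1/\epsilon)^{c\ln(1/\epsilon)}$, and we know of no
larger published lower bound for any graph~$H$.
See~\cite{GishS25} for a survey.

In this paper, we go beyond the quasi-polynomial range under a connectivity assumption.
We say that~$\P$ is \emph{very hard to test} if there is~$c>0$ such that
\[
  m_\P(\epsilon)\geq\exp\left(\exp\left(c\sqrt{\ln(1/\epsilon)}\right)\right)
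\]
for all small enough~$\epsilon$.
This grows faster than~$\exp(\ln^k(1/\epsilon))$ for every~$k$.
The \emph{core} of~$H$ is a smallest subgraph of~$H$ to which~$H$ has a homomorphism.
A graph~$F$ is \emph{solid} if it is $2$-connected, has at least four vertices,
and cannot be disconnected by deleting two adjacent vertices or by deleting two
disjoint edges. Every $3$-connected graph is solid, and so is~$K_{2,3}$.

\begin{thm}\label{thm:main}
  If the core of~$H$ has a solid induced subgraph~$F$, then \sfree{H} is very hard to test.
  If~$F$ is $3$-connected, then \free{H} is also very hard to test.
\end{thm}

The hypothesis does not require a clique or a large chromatic number.
For instance, the Kneser graph~$K(2k+1,k)$ with~$k\geq2$ is $3$-connected and is its own
core~\cite{GodsilR01}. It is $3$-chromatic and its shortest odd cycle has
length~$2k+1$. For~$k=2$ it is the Petersen graph.
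The graphs that escape Theorem~\ref{thm:main} have sparse cores.

\begin{cor}\label{cor:main}
  Let~$H$ be a graph with at least one edge. Either \sfree{H} is very hard to test, or the
  core of~$H$ is $3$-colorable, has no $3$-connected subgraph, and has at most~$2k-3$
  edges on every set of~$k\geq2$ vertices.
  Moreover, \free{H} is very hard to test whenever~$H$ has at least~$18$ vertices.
\end{cor}

The case~$F=K_{2,3}$ has a consequence for chordal graphs.
For any two graphs~$H_1$ and~$H_2$ and any~$\epsilon>0$, there is~$\delta>0$ such that a graph
that is $\delta$-close to both \free{H_1} and \free{H_2} is $\epsilon$-close to their
intersection. Gishboliner and Shapira~\cite[Section~3.2]{GishS25} asked whether~$\delta$ can
be taken polynomial in~$\epsilon$. The answer is negative, even with~$H_1=C_4$.

\begin{thm}\label{thm:chordal}
  There are a chordal graph~$H$ and a constant~$c>0$ such that the class of chordal graphs
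  with no induced~$H$ is very hard to test, and such that the following holds.
  For all small enough~$\epsilon$, there are arbitrarily large chordal graphs that are
  $\epsilon$-far from $\free{C_4}\cap\free{H}$ and $\delta$-close to \free{H},
  where $\delta=\exp(-\exp(c\sqrt{\ln(1/\epsilon)}))$.
\end{thm}

Our method gives nothing for the triangle or for the other odd cycles, and our lower bound
remains far below the known upper bounds.

\subsubsection*{Structure of the paper}

Section~\ref{sec:solid} collects the properties of solid graphs that we need.
The main step is Theorem~\ref{thm:scheme} in Section~\ref{sec:schemes}.
It gives dense constraints on the edges of~$F$ that force the values
written on the vertices to have sum zero in a very large group~$\Z_K^d$.

We prove it by repeatedly doubling~$d$.
In Section~\ref{sec:progressions}, we encode a zero sum by arithmetic progressions along
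the cycles of~$F$, and we check these progressions with Behrend's sphere argument.
The usual way to avoid reductions modulo~$K$ in that argument costs a
factor~$2^{-\Theta(d)}$ in density, and this is why it only gives a quasi-polynomial bound.
The loss disappears if the progressions are already known to be approximately correct.
In Section~\ref{sec:approximate}, we show that one exact equation in four variables can
certify many approximate equations.
The constraints for dimension~$d$ thus provide the approximate information needed in
dimension~$2d$, and each doubling costs only a polynomial factor in the final dimension.
Theorems~\ref{thm:main} and~\ref{thm:chordal} are deduced in
Sections~\ref{sec:main proof} and~\ref{sec:chordal proof}.

Several ingredients are borrowed.
Viewing the edges as players who check an equation goes back to Chandra, Furst and
Lipton~\cite{ChandraFL83}. Hiding a witness from every pair of vertices is inspired by
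secret sharing and its use in zero-knowledge proofs~\cite{IshaiKOS07}.
The distributions of Section~\ref{sec:approximate} are Riesz products~\cite{Zygmund59}.
The use of cores comes from~\cite{Alon02}, and placing hard bipartite graphs between cliques
and independent sets comes from~\cite{GishS21}.

\section{Solid graphs}
\label{sec:solid}

\begin{prop}\label{prop:solid}
  A graph has a solid induced subgraph if it is not $3$-colorable, or if it has a
  $3$-connected subgraph, or if some set of~$k\geq2$ vertices spans at least~$2k-2$ edges.
\end{prop}
\begin{proof}
  In the first case, let~$F$ be a minimal induced subgraph that is not $3$-colorable.
  It has at least four vertices. If~$F$ were separated by a clique or by at most two
  edges, we could $3$-color the two sides and permute the colors on one side to
  obtain a $3$-coloring of~$F$. So~$F$ is solid.

  In the second case, the graph induced by the vertices of the subgraph is $3$-connected,
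  and hence solid.

  In the third case, let~$F$ be a minimal induced subgraph with~$k\geq2$ vertices and at
  least~$2k-2$ edges. Then~$k\geq4$, and every degree in~$F$ is at least~$3$.
  We apply minimality to the two sides of a separation.
  If they share at most one vertex, then~$F$ has at most~$2(k+1)-6$ edges.
  If they share two adjacent vertices, then~$F$ has at most~$2(k+2)-7$ edges.
  If they are disjoint and joined by two disjoint edges, then~$F$ has at most~$2k-6+2$
  edges. All three numbers are less than~$2k-2$, so~$F$ is solid.
\end{proof}

A pair~$\{u,v\}$ of vertices of~$F$ is \emph{good} if~$F-\{u,v\}$ is connected and each
of its edges lies on a cycle of~$F$ that contains at most one of~$u$ and~$v$.

\begin{lemma}\label{lem:good}
  In a solid graph every edge is a good pair.
  In a $3$-connected graph every pair is good.
\end{lemma}
\begin{proof}
  If~$F$ is $3$-connected, then~$F-\{u,v\}$ is connected and~$F-u$ is $2$-connected.
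  This proves the second statement.

  Let~$uv$ be an edge of a solid graph~$F$. The graph~$F'=F-\{u,v\}$ is connected.
  Let~$e$ be an edge of~$F'$. We may assume that~$e$ is on no cycle of~$F'$, so that~$F'-e$
  has two components~$A$ and~$B$.
  Since~$e$ is not a bridge of~$F$, both components have a neighbor in~$\{u,v\}$.
  If one of~$u$ and~$v$ has neighbors in both, it lies on a cycle through~$e$ that avoids
  the other. Otherwise, deleting the disjoint edges~$e$ and~$uv$ disconnects~$F$,
  which is impossible.
\end{proof}

In the next three sections, $F$ is a fixed solid graph with vertex set~$V$, and~$f=|V|$.
Given an abelian group~$\Lambda$, a vector~$a\in\Lambda^V$ is \emph{balanced}
if~$\sum_{v\in V}a_v=0$.

\section{Progressions on cycles}
\label{sec:progressions}

Let~$K>f$ be a prime and let~$\Lambda=\Z_K^d$.
A \emph{frame} is a tuple~$C=(v_0,\dots,v_{\ell-1};k)$, where~$v_0,\dots,v_{\ell-1}$ are the
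vertices of a cycle of~$F$ in cyclic order and~$2\leq k\leq\ell-1$.
Let~$\C$ be the set of all frames.
A \emph{labeling}~$x$ gives an element~$x(C,v)\in\Lambda$ to each frame~$C$ and each
vertex~$v$ of~$C$. We write~$x_v$ for the family of all elements given to~$v$.
The labeling is \emph{valid} if $x(C,v_0),\dots,x(C,v_{\ell-1})$ is an arithmetic
progression for every frame~$C$. The valid labelings form a group.

For a frame~$C$ as above, set
\[
  c_C(v_0)=k-1,\qquad c_C(v_1)=-k,\qquad c_C(v_k)=1,
\]
and~$c_C(v)=0$ for its other vertices. Define
\[
  \chi_v(x_v)=\sum_{C\ni v}c_C(v)\,x(C,v)
  \qquad\text{and}\qquad
  \chi(x)=(\chi_v(x_v))_{v\in V}.
\]
Every arithmetic progression satisfies~$(k-1)y_0-ky_1+y_k=0$, so~$\chi(x)$ is balanced
when~$x$ is valid. Each~$\chi_v$ is onto~$\Lambda$, because~$v$ is the first vertex of some
frame. The next lemma says that a good pair learns nothing from a random valid labeling
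about the other entries of~$\chi(x)$.

\begin{lemma}\label{lem:sharing}
  Every balanced vector~$a$ is the image under~$\chi$ of the same number of valid labelings.
  If~$x$ is chosen uniformly among them and~$\{u,v\}$ is good, then~$(x_u,x_v)$ is uniformly
  distributed on~$\chi_u^{-1}(a_u)\times\chi_v^{-1}(a_v)$.
\end{lemma}
\begin{proof}
  Fix a good pair~$\{u,v\}$ and let~$X_0$ be the group of valid labelings that vanish
  at~$u$ and~$v$. Let~$ww'$ be an edge of~$F-\{u,v\}$.
  There is a frame~$C=(v_0,\dots,v_{\ell-1};k)$ with~$v_0=w$ and~$v_1=w'$ in which no vertex
  other than~$v_k$ belongs to~$\{u,v\}$.
  For~$t\in\Lambda$, set~$x(C,v_i)=(i-k)t$ and let~$x$ be zero on all other frames.
  Then~$x\in X_0$, and~$\chi(x)$ equals~$-k(k-1)t$ at~$w$, equals~$k(k-1)t$ at~$w'$, and is
  zero elsewhere. As~$k(k-1)$ is invertible modulo~$K$ and~$F-\{u,v\}$ is connected,
  $\chi(X_0)$ contains every balanced vector that vanishes at~$u$ and~$v$.

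  Now take any~$x_u\in\chi_u^{-1}(a_u)$ and~$x_v\in\chi_v^{-1}(a_v)$.
  Two terms of an arithmetic progression of length at most~$f$ in~$\Lambda$ can be chosen
  freely, so~$(x_u,x_v)$ extends to a valid labeling~$x$.
  The vector~$a-\chi(x)$ is balanced and vanishes at~$u$ and~$v$.
  After adding an element of~$X_0$, we therefore have~$\chi(x)=a$.
  Both statements follow, since the non-empty fibers of a group homomorphism all have the
  same size.
\end{proof}

We now explain how the edges of a cycle can check a progression.
Let~$\T=\mathbb{R}/\Z$ and let~$\|\phi\|$ be the distance from~$\phi\in\T$ to~$0$.
For~$y\in\Z_K$ we write~$\|y\|=\|y/K\|$.
For~$y\in\Z_K^d$, let~$\bar y$ be its representative in~$\{0,\dots,K-1\}^d$,
and let~$|\bar y|$ be the Euclidean norm of this vector.

The \emph{slopes} of a sequence~$y_0,\dots,y_{\ell-1}\in\Z_K^d$ are
\[
  s_i=(\ell-1)(y_{i+1}-y_i)\quad(0\leq i\leq\ell-2)
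  \qquad\text{and}\qquad
  s_*=y_{\ell-1}-y_0 .
\]
If the sequence is written along a cycle, each slope is determined by the two ends of one edge.
In an arithmetic progression, all slopes are equal to~$(\ell-1)(y_1-y_0)$.

\begin{lemma}\label{lem:sphere}
  Let~$3\leq\ell\leq f$ and~$0<\eta<f^{-3}$.
  The sequence~$y_0,\dots,y_{\ell-1}$ is an arithmetic progression if
  \begin{enumerate}[(i)]
  \item for~$1\leq i\leq\ell-2$, every coordinate~$z$ of~$y_{i-1}-2y_i+y_{i+1}$
    has~$\|z\|\leq\eta$;
  \item every coordinate~$z$ of~$s_*$ has~$\|z\|>f^2\eta$; and
  \item $|\bar s_i|=|\bar s_*|$ for every~$i$.
  \end{enumerate}
\end{lemma}
\begin{proof}
  Put~$\Delta_i=y_{i+1}-y_i$, so that~$s_i-s_*=\sum_{j=0}^{\ell-2}(\Delta_i-\Delta_j)$.
  By~(i), every coordinate~$z$ of~$s_i-s_*$ has~$\|z\|\leq f^2\eta$.
  By~(ii), the coordinates of~$\bar s_i-\bar s_*$ therefore have absolute value at
  most~$f^2\eta K$.
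  The vector~$\sum_i(\bar s_i-\bar s_*)$ is zero modulo~$K$, and its coordinates have
  absolute value at most~$f^3\eta K<K$. Hence it is zero. With~(iii), this gives
  \[
    \sum_i|\bar s_i-\bar s_*|^2=\sum_i|\bar s_i|^2-(\ell-1)|\bar s_*|^2=0 .
  \]
  So all slopes are equal. Since~$\ell-1$ is invertible, all the~$\Delta_i$ are equal.
\end{proof}

\section{Approximate sums}
\label{sec:approximate}

In this section, four vertices hold points~$\phi^1,\dots,\phi^4$ of~$\T^M$.
Each of them chooses an element of~$\Z_K$ that is slightly biased by its own point.
If the four elements have sum zero, then two disjoint edges can check
that~$\phi^1+\dots+\phi^4$ is close to zero.

\begin{lemma}\label{lem:approximate}
  There is an absolute constant~$c_0\geq1$ with the following property.
  Let~$0<\eta<\frac12$, and let~$M\geq1$ and~$K\geq(2/\eta)^{c_0M}$ be integers.
  There are a set~$A\subseteq\Z_K\times\T^M$ and, for each~$\phi\in\T^M$, a probability
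  distribution~$\nu_\phi$ on~$\Z_K$ such that the following holds.
  \begin{enumerate}[(a)]
  \item\label{it:sound} If~$(\theta,\phi)\in A$ and~$(-\theta,\phi')\in A$,
    then~$\|\phi_i+\phi'_i\|<\eta$ for every~$i\in[M]$.
  \item\label{it:complete} If~$\theta_1$ and~$\theta_2$ are independent with
    distributions~$\nu_{\phi^1}$ and~$\nu_{\phi^2}$,
    then $(\theta_1+\theta_2,\phi^1+\phi^2)\in A$ with probability at least~$1-M\eta$.
  \item\label{it:coupling} If~$\phi^1+\phi^2+\phi^3+\phi^4=0$, then there are pairwise
    independent random variables~$\theta_1,\dots,\theta_4$ with
    distributions~$\nu_{\phi^1},\dots,\nu_{\phi^4}$ whose sum is always zero.
  \end{enumerate}
\end{lemma}
\begin{proof}
  \resetClaimCounter
  Write~$e(w)=\exp(2\pi\mathrm{i}w)$. Set
  \[
    \beta=\tfrac1{10},\qquad N=\lceil4/\eta\rceil,\qquad R=\lceil c_1\ln(2/\eta)\rceil,
  \]
  where~$c_1$ is a large absolute constant.
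  We choose~$c_0$ large enough that~$K\geq5^{MR}$.

  \begin{claim}\label{claim:concentration}
    Let~$n_1,\dots,n_R\in[N]$ and unit complex numbers~$\zeta_1,\dots,\zeta_R$ be random.
    For~$w\in\T$, set~$Y_r(w)=\re(\zeta_re(n_rw))$ and~$g(w)=\frac1R\sum_rY_r(w)$.
    Assume that
    \[
      \E\prod_{r\in I}Y_r(w)=\prod_{r\in I}\E Y_r(w)
    \]
    for all~$I\subseteq[R]$ and all~$w$.
    Then with probability at least~$1-\eta$, we have~$|g(w)-\E g(w)|<\beta^2/4$ for all~$w$.
  \end{claim}
  \begin{proof}
    Fix~$w$, and let~$\gamma=\beta^2/8$ and~$\lambda=\pm\gamma/2$.
    For~$|y|\leq1$ we have $\exp(\lambda y-\lambda^2)\leq1+\lambda y$. Hence
    \[
      \E\exp\bigl(\lambda Rg(w)-\lambda^2R\bigr)
      \leq\prod_r\bigl(1+\lambda\E Y_r(w)\bigr)
      \leq\exp\bigl(\lambda R\,\E g(w)\bigr).
    \]
    By Markov's inequality, $|g(w)-\E g(w)|\geq\gamma$ has probability at
    most $2\exp(-\gamma^2R/4)$.
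    The function~$g-\E g$ is $4\pi N$-Lipschitz, so it suffices to exclude this event
    at~$\lceil4\pi N/\gamma\rceil$ equally spaced points.
    The union bound is at most~$\eta$ if~$c_1$ is large enough.
  \end{proof}

  We first apply the claim with~$\zeta_r=1$ and with~$n_1,\dots,n_R$ independent and uniform
  in~$[N]$. If~$\|w\|\geq\eta$, then~$|\E e(n_rw)|\leq1/(2N\|w\|)\leq\frac18$.
  We can therefore fix~$n_1,\dots,n_R$ such that
  \begin{equation}\label{eq:frequencies}
    \frac1R\sum_{r=1}^R\cos(2\pi n_rw)\leq\frac12
    \qquad\text{whenever }\|w\|\geq\eta .
  \end{equation}

  Identify the integers~$0\leq j<MR$ with the pairs~$(i,r)\in[M]\times[R]$, and
  set~$\psi_j(\theta)=e(5^j\theta/K)$ for~$\theta\in\Z_K$.
  For polynomials of small degree, these characters behave like independent variables.

  \begin{claim}\label{claim:lacunary}
    For each~$j$, let~$g_j(z)$ be a linear combination of~$z^{-2},\dots,z^2$.
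    The average of~$\prod_jg_j(\psi_j(\theta))$ over~$\theta\in\Z_K$ is the product of the
    constant terms of the~$g_j$.
  \end{claim}
  \begin{proof}
    A sum~$\sum_jm_j5^j$ with integers~$|m_j|\leq2$ has absolute value less than~$K$,
    and it is zero only if all the~$m_j$ are zero.
    So every other term in the expansion of the product has average zero.
  \end{proof}

  For~$j=(i,r)$, let~$t_j(\theta,\phi)=\psi_j(\theta)e(-n_r\phi_i)$, and define
  \[
    \nu_\phi(\theta)=\frac1K\prod_j\bigl(1+2\beta\re t_j(\theta,\phi)\bigr).
  \]
  This is a probability distribution by Claim~\ref{claim:lacunary}.
  For~$i\in[M]$ and~$w\in\T$, define
  \[
    S_i(\theta,w)=\frac1R\sum_{r=1}^R\re\bigl(\psi_{(i,r)}(\theta)e(-n_rw)\bigr).
  \]
  Let~$A$ be the set of pairs~$(\theta,\phi)$ such that~$S_i(\theta,\phi_i)>S_i(\theta,w)$
  for every~$i$ and every~$w$ with~$\|w-\phi_i\|\geq\eta$.

  To prove~\eqref{it:sound}, note that~$S_i(-\theta,w)=S_i(\theta,-w)$.
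  If~$\|\phi_i+\phi'_i\|\geq\eta$, then the first hypothesis
  gives~$S_i(\theta,\phi_i)>S_i(\theta,-\phi'_i)$ and the second gives the opposite inequality.

  To prove~\eqref{it:complete}, fix~$i$ and put~$\phi=\phi^1+\phi^2$ and
  \[
    \zeta_r=t_{(i,r)}(\theta_1,\phi^1)\,t_{(i,r)}(\theta_2,\phi^2).
  \]
  With the notation of Claim~\ref{claim:concentration}, we
  have~$g(w)=S_i(\theta_1+\theta_2,\phi_i-w)$.
  The constant term of~$t^{\pm1}(1+\beta t+\beta t^{-1})$ is~$\beta$.
  By Claim~\ref{claim:lacunary} and the independence of~$\theta_1$ and~$\theta_2$,
  it follows that~$\E\prod_{r\in I}\zeta_r^{\pm1}=\beta^{2|I|}$ for every~$I$ and every
  choice of signs. Therefore
  \[
    \E\prod_{r\in I}Y_r(w)=\prod_{r\in I}\beta^2\cos(2\pi n_rw),
  \]
  and Claim~\ref{claim:concentration} applies.
  We have~$\E g(0)=\beta^2$, while~$\E g(w)\leq\beta^2/2$ for~$\|w\|\geq\eta$
  by~\eqref{eq:frequencies}.
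  So with probability at least~$1-\eta$, we have~$g(0)>g(w)$ whenever~$\|w\|\geq\eta$.
  A union bound over~$i$ gives~\eqref{it:complete}.

  It remains to prove~\eqref{it:coupling}.
  For unit complex numbers with~$z_1z_2z_3z_4=1$, set
  \[
    P(z_1,z_2,z_3,z_4)=1+\beta\sum_k\bigl(z_k+z_k^{-1}\bigr)
    +\beta^2\sum_{k\neq l}z_kz_l^{-1}+\beta^2\sum_{k<l}z_kz_l .
  \]
  This is a symmetric function. It is real because~$z_1z_2$ is conjugate to~$z_3z_4$,
  and similarly for the two other pairings.
  It is positive because~$8\beta+18\beta^2<1$.
  After the substitution~$z_4=(z_1z_2z_3)^{-1}$, the exponents of~$z_3$ lie between~$-2$
  and~$2$, and the part of~$P$ that does not depend on~$z_3$ is
  \begin{equation}\label{eq:constant term}
    \bigl(1+\beta z_1+\beta z_1^{-1}\bigr)\bigl(1+\beta z_2+\beta z_2^{-1}\bigr).
  \end{equation}
  If the~$\theta_k$ have sum zero, then~$\prod_kt_j(\theta_k,\phi^k)=1$ for every~$j$,
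  since the~$\phi^k$ also have sum zero. We give such a quadruple the weight
  \[
    \frac1{K^3}\prod_jP\bigl(t_j(\theta_1,\phi^1),\dots,t_j(\theta_4,\phi^4)\bigr).
  \]
  Fix~$\theta_1$ and~$\theta_2$ and sum over~$\theta_3$.
  By Claim~\ref{claim:lacunary} and~\eqref{eq:constant term}, the result
  is~$\nu_{\phi^1}(\theta_1)\nu_{\phi^2}(\theta_2)$.
  So the weights form a probability distribution, and by symmetry all six pairs have the
  required distribution.
\end{proof}

\section{Sum schemes}
\label{sec:schemes}

\begin{definition}\label{def:scheme}
  Let~$\Lambda$ be a finite abelian group. A \emph{sum scheme} on~$F$ over~$\Lambda$ has a
  finite set of \emph{states}~$\Omega_v$ for each vertex~$v$,
  a \emph{value}~$\val(\omega)\in\Lambda$ for each state~$\omega$, and a
  set~$E_{uv}\subseteq\Omega_u\times\Omega_v$ for each edge~$uv$.
  A \emph{solution} is a family~$(\omega_v)_{v\in V}$ of states such
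  that~$(\omega_u,\omega_v)\in E_{uv}$ for every edge~$uv$.
  The scheme also has a distribution~$\kappa_{v,t}$ on the states of~$v$ with value~$t$, for
  each~$v\in V$ and~$t\in\Lambda$, and a distribution~$\mu_a$ on~$\prod_v\Omega_v$ for each
  balanced vector~$a$. We require that
  \begin{enumerate}
  \item\label{it:sum} the values of every solution have sum zero; and
  \item\label{it:product} for every balanced~$a$ and every good pair~$\{u,v\}$, the marginal
    of~$\mu_a$ on~$\Omega_u\times\Omega_v$ is the product~$\kappa_{u,a_u}\otimes\kappa_{v,a_v}$.
  \end{enumerate}
  The \emph{success} of the scheme is the probability that a sample of~$\mu_a$ is a solution,
  where~$a$ is a uniformly random balanced vector.
\end{definition}

Condition~\ref{it:sum} will make solutions rare. Condition~\ref{it:product} and a large
success will make it expensive to destroy all of them.

\begin{thm}\label{thm:scheme}
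  For every solid graph~$F$ there is a constant~$c_F$ such that, for every integer~$m\geq1$,
  there is a sum scheme on~$F$ over a group of order at least~$2^{2^m}$ with success at
  least~$2^{-c_Fm^2}$.
\end{thm}
\begin{proof}
  \resetClaimCounter
  A \emph{corner} is a pair~$(C,i)$, where~$C=(v_0,\dots,v_{\ell-1};k)$ is a frame
  and~$1\leq i\leq\ell-2$. Let~$T$ be the number of corners, so that~$f\leq|\C|\leq T$. Set
  \[
    D=2^mT,\qquad M=2T,\qquad \eta=\frac1{10Tf^2D}.
  \]
  Let~$K$ be the least prime with~$K\geq(2/\eta)^{c_0M}$.
  Then~$K>f$, $1/K\leq\eta<f^{-3}$ and~$K=2^{O(m)}$.
  Here and below, implied constants depend only on~$F$.
  We fix the set~$A$ and the distributions~$\nu_\phi$ given by Lemma~\ref{lem:approximate}.

  There is a trivial scheme over~$\Z_K^T$, in which each state is its own value,
  $E_{uv}=\{(0,0)\}$, and all the distributions are point masses.
  Its success is~$K^{-T(f-1)}=2^{-O(m)}$.
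  We show that if~$T$ divides~$d$ and~$2d\leq D$, then a scheme over~$\Z_K^d$ with
  success~$p$ gives a scheme over~$\Z_K^{2d}$ with success at least
  \begin{equation}\label{eq:step}
    \frac{p}{2(DK^2)^{|\C|}}=2^{-O(m)}p .
  \end{equation}
  Applying this~$m$ times gives a scheme over~$\Z_K^D$ and proves the theorem.

  So let a scheme over~$\Z_K^d$ with success~$p$ be given. We call it the old scheme.
  From now on, labelings take their values in~$\Z_K^{2d}$.
  Split the~$2d$ coordinates of this group into~$d/T$ blocks of size~$M$.
  There are exactly~$d$ pairs made of a corner and a block, and we use these pairs to
  index the coordinates of~$\Z_K^d$.

  Consider such an index~$\tau$, with corner~$(C,i)$ and block~$B$.
  Its four \emph{active} vertices are~$w_1=v_{i-1}$, $w_2=v_i$, $w_3=v_{i+1}$, and a fixed
  neighbor~$w_4$ of~$w_3$ outside~$\{w_1,w_2\}$.
  This neighbor exists because~$F-\{w_1,w_2\}$ is connected and has at least two vertices.
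  Given a labeling~$x$, let~$y_k$ be the restriction of~$x(C,w_k)$ to~$B$
  for~$k\leq3$, and define points of~$\T^M$ by
  \[
    \phi^\tau_{w_1}=y_1/K,\qquad
    \phi^\tau_{w_2}=-2y_2/K,\qquad
    \phi^\tau_{w_3}=y_3/K,\qquad
    \phi^\tau_{w_4}=0 .
  \]
  Each~$\phi^\tau_v$ depends only on~$x_v$. If~$x$ is valid, these four points have sum zero.

  The new scheme depends on a balanced vector~$\sigma\in(\Z_K^d)^V$ and on
  integers~$(Q_C)_{C\in\C}$, which are chosen in Claim~\ref{claim:success}.
  For an old state~$\omega_v$, write~$\theta_v=\val(\omega_v)-\sigma_v$.
  A new state of~$v$ is a pair~$(x_v,\omega_v)$ such that~$\theta_v(\tau)=0$ whenever~$v$ is
  not active for~$\tau$. Its value is~$\chi_v(x_v)$.
  A family of new states defines a labeling~$x$, and we impose the following conditions.
  \begin{enumerate}[(E1)]
  \item $(\omega_u,\omega_v)\in E_{uv}$ for every edge~$uv$.
  \item For every index~$\tau$ and each of its edges~$uv\in\{w_1w_2,w_3w_4\}$,
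    \[
      \bigl(\theta_u(\tau)+\theta_v(\tau),\ \phi^\tau_u+\phi^\tau_v\bigr)\in A .
    \]
  \item For every frame~$C$, every coordinate~$z$ of the slope~$s_*$ of~$x$ on~$C$
    has~$\|z\|>f^2\eta$.
  \item For every frame~$C$, every slope~$s$ of~$x$ on~$C$ has~$|\bar s|^2=Q_C$.
  \end{enumerate}
  Each individual condition involves only the two ends of one edge.
  The new set~$E'_{uv}$ consists of the pairs of states that meet all the conditions on~$uv$.

  \begin{claim}
    The values of every new solution have sum zero.
  \end{claim}
  \begin{proof}
    By~(E1), the old states form a solution of the old scheme. Since~$\sigma$ is balanced,
    $\sum_v\theta_v=0$. For every index~$\tau$, this reads
    \[
      \theta_{w_1}(\tau)+\theta_{w_2}(\tau)=-\bigl(\theta_{w_3}(\tau)+\theta_{w_4}(\tau)\bigr).
    \]
    By~(E2) and Lemma~\ref{lem:approximate}\eqref{it:sound}, every coordinate
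    of~$\phi^\tau_{w_1}+\dots+\phi^\tau_{w_4}$ is within~$\eta$ of zero.
    As~$\tau$ ranges over all corners and blocks, this is condition~(i) of
    Lemma~\ref{lem:sphere} for every frame.
    Conditions~(ii) and~(iii) are given by~(E3) and~(E4).
    So~$x$ is valid and~$\chi(x)$ is balanced.
  \end{proof}

  For a balanced vector~$a\in(\Z_K^{2d})^V$, we define~$\mu'_a$ by three successive choices.
  \begin{enumerate}
  \item Choose~$x$ uniformly among the valid labelings with~$\chi(x)=a$.
  \item Independently for each~$\tau$, choose the four elements~$\theta_{w_k}(\tau)$ by
    Lemma~\ref{lem:approximate}\eqref{it:coupling} applied to the points~$\phi^\tau_{w_k}$.
    Set~$\theta_v(\tau)=0$ for the other vertices. The vector~$\theta=(\theta_v)_{v\in V}$
    is balanced.
  \item Choose~$(\omega_v)_{v\in V}$ with the old distribution~$\mu_{\theta+\sigma}$.
  \end{enumerate}
  The distribution~$\kappa'_{v,t}$ is defined by the corresponding choices at one vertex.
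  We take~$x_v$ uniformly in~$\chi_v^{-1}(t)$.
  We then take the coordinates~$\theta_v(\tau)$ independently, with
  distribution~$\nu_{\phi^\tau_v}$ if~$v$ is active for~$\tau$ and equal to zero otherwise.
  Finally, we take~$\omega_v$ with distribution~$\kappa_{v,\theta_v+\sigma_v}$.

  \begin{claim}
    The marginal of~$\mu'_a$ on a good pair~$\{u,v\}$
    is~$\kappa'_{u,a_u}\otimes\kappa'_{v,a_v}$.
  \end{claim}
  \begin{proof}
    By Lemma~\ref{lem:sharing}, $x_u$ and~$x_v$ are independent and uniform
    in~$\chi_u^{-1}(a_u)$ and~$\chi_v^{-1}(a_v)$.
    Conditionally on the whole of~$x$, the vectors~$\theta_u$ and~$\theta_v$ are independent
    by Lemma~\ref{lem:approximate}\eqref{it:coupling}.
    Their conditional distributions depend only on~$x_u$ and on~$x_v$ respectively, and are
    those used in the definition of~$\kappa'$.
    Conditionally on~$x$ and~$\theta$, the pair~$(\omega_u,\omega_v)$ has
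    distribution~$\kappa_{u,\theta_u+\sigma_u}\otimes\kappa_{v,\theta_v+\sigma_v}$,
    by condition~\ref{it:product} for the old scheme.
  \end{proof}

  \begin{claim}\label{claim:success}
    For some choice of~$\sigma$ and~$(Q_C)_{C\in\C}$, the success of the new scheme is at
    least~\eqref{eq:step}.
  \end{claim}
  \begin{proof}
    Let~$a$ be a uniformly random balanced vector.
    By Lemma~\ref{lem:sharing}, $x$ is then a uniformly random valid labeling.
    In particular, the slope~$s_*$ of each frame is uniform in~$\Z_K^{2d}$.
    So~(E3) fails with probability at most
    \[
      2d\,|\C|\left(2f^2\eta+\frac1K\right)\leq3DTf^2\eta .
    \]
    By Lemma~\ref{lem:approximate}\eqref{it:complete}, (E2) fails with probability at
    most~$2dM\eta\leq2DT\eta$.
    By the choice of~$\eta$, both conditions hold with probability at least~$\frac12$.
    This event depends only on~$(x,\theta)$, whose distribution does not involve~$\sigma$.

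    Now take~$\sigma$ uniformly among the balanced vectors, independently of~$(x,\theta)$.
    Given~$(x,\theta)$, the vector~$\theta+\sigma$ is a uniform balanced vector, so~(E1) holds
    with conditional probability~$p$.
    Hence there is a fixed~$\sigma$ for which~(E1), (E2) and~(E3) hold together with
    probability at least~$p/2$.

    Since~$x$ is valid, all slopes~$s$ of a given frame are equal, and the
    integer~$|\bar s|^2$ takes at most~$DK^2$ values.
    It remains to let~$(Q_C)_{C\in\C}$ be the most likely family of these values,
    given that~(E1), (E2) and~(E3) hold.
  \end{proof}
  The three claims give the required scheme over~$\Z_K^{2d}$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}
\label{sec:main proof}
\resetClaimCounter

Let~$h=|V(H)|$, let~$H_0$ be the core of~$H$, and let~$F$ be a solid induced subgraph of~$H_0$.
Fix~$m\geq1$ and take the scheme of Theorem~\ref{thm:scheme}, with group~$\Lambda$ and
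success~$p$. Let~$\kappa_v$ be the average of~$\kappa_{v,t}$ over~$t\in\Lambda$.
A \emph{run} of the scheme is a sample of~$\mu_a$ for a uniformly random balanced vector~$a$.
Any two entries of~$a$ are independent and uniform.
So in a run, the states of a good pair~$\{u,v\}$ have distribution~$\kappa_u\otimes\kappa_v$.

Let~$\I$ be the set of isomorphisms from~$F$ to induced subgraphs of~$H$.
We place one copy of the scheme on each of them.
A \emph{type} for~$w\in V(H)$ is a choice of a state of~$v$ for each
pair~$(\iota,v)$ with~$\iota\in\I$ and~$\iota(v)=w$.
The \emph{weight} of a type is the product of the probabilities of its states under the
distributions~$\kappa_v$. The weights of the types for~$w$ have sum~$1$.

Let~$N$ be a large integer. The graph~$G$ has a part~$V_w$ for each~$w\in V(H)$.
For each type of weight~$\lambda$, this part has~$\lceil\lambda N\rceil$ vertices of that type.
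A vertex of~$V_w$ is adjacent to a vertex of~$V_{w'}$ if~$ww'\in E(H)$ and if their states
for~$\iota$ form a pair of~$E_{uv}$ whenever~$\iota\in\I$, $\iota(u)=w$ and~$\iota(v)=w'$.
Note that~$uv$ is then an edge of~$F$, as the image of~$\iota$ is induced.
There are no other edges.
For large~$N$, each part has between~$N$ and~$2N$ vertices, and at most~$2N/|\Lambda|$ of them
have a prescribed value in a prescribed component.
In particular, $n=|V(G)|$ satisfies~$hN\leq n\leq2hN$.

\begin{claim}\label{claim:few}
  There are at most~$|\I|n^h/|\Lambda|$ injective homomorphisms from~$H$ to~$G$.
\end{claim}
\begin{proof}
  Let~$g$ be one of them, let~$\pi:G\to H$ send~$V_w$ to~$w$, and let~$\rho:H\to H_0$ be a
  homomorphism. By the minimality of~$H_0$, the restriction of~$\rho\circ\pi\circ g$ to~$H_0$ is
  an automorphism. So~$\pi\circ g$ is injective on~$H_0$ and preserves its non-edges.
  Its restriction~$\iota$ to~$F$ therefore belongs to~$\I$.

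  The states for~$\iota$ of the vertices~$g(v)$, $v\in V(F)$, form a solution, so their values
  have sum zero. Once~$\iota$ and the images of all but one vertex of~$F$ are chosen,
  at most~$2N/|\Lambda|\leq n/|\Lambda|$ choices remain for the last one.
\end{proof}

\begin{claim}\label{claim:far}
  The graph~$G$ is $p^{|\I|}/(4h^2)$-far from \sfree{H}.
  If~$F$ is $3$-connected, it is also $p^{|\I|}/(4h^2)$-far from \free{H}.
\end{claim}
\begin{proof}
  Take independent runs of the scheme, one for each~$\iota\in\I$.
  They determine a type for each~$w\in V(H)$. Choose a uniformly random vertex~$z_w\in V_w$ of
  this type. With probability~$p^{|\I|}$ all the runs are solutions, and then the
  vertices~$z_w$ induce a copy of~$H$.

  Let~$ww'$ be an edge of~$H$. If~$w$ and~$w'$ both lie in the image of some~$\iota$, their
  preimages are adjacent, and so they form a good pair by Lemma~\ref{lem:good}.
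  The types of~$z_w$ and~$z_{w'}$ are therefore independent and distributed according to their
  weights. Consequently, $(z_w,z_{w'})$ equals any given pair of vertices with probability at
  most~$N^{-2}$.
  If~$F$ is $3$-connected, then all its pairs are good, and the same bound holds for all
  distinct~$w$ and~$w'$.

  Suppose that fewer than~$p^{|\I|}N^2$ pairs of~$G$ are modified.
  By the union bound, with positive probability the vertices~$z_w$ induce a copy of~$H$ in~$G$
  and none of its edges is modified.
  If~$F$ is $3$-connected, we can also require that none of its non-edges is modified.
  The claim follows since~$n\leq2hN$.
\end{proof}

Given a small~$\epsilon$, take~$m=\lfloor c\sqrt{\ln(1/\epsilon)}\rfloor$, where~$c>0$ is small
enough in terms of~$H$ that~$2^{-c_Fm^2|\I|}/(4h^2)\geq\epsilon$.
By Claim~\ref{claim:far}, $G$ is $\epsilon$-far from the class under consideration.
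By Claim~\ref{claim:few}, a random set of~$q$ vertices contains a copy of~$H$, induced or not,
with probability at most~$|\I|q^h/|\Lambda|$.
This is less than~$\frac12$ unless
\[
  q\geq\left(\frac{2^{2^m}}{2|\I|}\right)^{1/h}.
\]
As~$N$ can be arbitrarily large, the class is very hard to test.
\qed

\begin{proof}[Proof of Corollary~\ref{cor:main}]
  The first statement follows from Theorem~\ref{thm:main} and Proposition~\ref{prop:solid}.
  For the second, the Ramsey number~$R(4,4)$ is~$18$, so~$H$ or its complement contains~$K_4$.
  Complementation does not change the sample size needed to test \free{H}, so we may assume
  that~$H$ does. A homomorphism is injective on cliques, hence the core of~$H$ also contains the
  $3$-connected graph~$K_4$.
\end{proof}

\section{Proof of Theorem~\ref{thm:chordal}}
\label{sec:chordal proof}
\resetClaimCounter

The graph~$H$ has a clique~$\{c_1,\dots,c_5\}$, a vertex~$u$ with
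neighborhood $\{c_1,c_2,c_3,c_4\}$, and a vertex~$v$ with neighborhood~$\{c_1,c_2,c_3,c_5\}$.
In addition, for each~$i\in[5]$ it has a path~$P_i$ on~$i+3$ new vertices, whose first vertex
is joined to~$c_i$. This is a chordal graph with~$37$ vertices.

Let~$F$ be the~$K_{2,3}$ with sides~$\{u,v\}$ and~$\{c_1,c_2,c_3\}$.
Fix~$m\geq1$ and take the scheme of Theorem~\ref{thm:scheme}, with group~$\Lambda$ and
success~$p$. For a balanced vector~$\sigma$ and a uniformly random~$t\in\Lambda$, let~$a$ be
obtained from~$\sigma$ by adding~$t$ at~$u$ and subtracting~$t$ at~$v$.
If~$\sigma$ is uniform, then so is~$a$.
We can therefore fix~$\sigma$ such that a sample of~$\mu_a$ is a solution with probability at
least~$p$. Give the states of~$u$, $v$ and~$c_i$ the weights~$\kappa_u$, $\kappa_v$
and~$\kappa_{c_i,\sigma_{c_i}}$ respectively, where~$\kappa_u$ and~$\kappa_v$ are the averages
used in Section~\ref{sec:main proof}.
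In this sample, the two states on any edge of~$F$ are independent and distributed according to
their weights.

The graph~$G$ has one part for each vertex of~$H$.
We write~$U$, $W$ and~$B_i$ for the parts of~$u$, $v$ and~$c_i$, and~$L_{i,j}$ for the part of
the $j$-th vertex of~$P_i$.
The parts of the vertices of~$F$ have~$\lceil\lambda N\rceil$ vertices for each state of
weight~$\lambda$, and the other parts have~$N$ vertices.
The parts~$U$ and~$W$ are independent sets and all the others are cliques.
For an edge of~$F$, two vertices of the corresponding parts are adjacent if the scheme
accepts their states on this edge.
For every other edge of~$H$, the two parts are completely joined.
There are no further edges. For large~$N$, we have~$37N\leq n\leq74N$, where~$n=|V(G)|$.

The set~$B=B_1\cup\dots\cup B_5$ is a clique. We can reduce~$G$ to~$B$ by deleting simplicial
vertices, first those of~$U\cup W$ and then those of the parts~$L_{i,j}$ in decreasing order
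of~$j$. So~$G$ is chordal.

Let~$G^+$ be obtained from~$G$ by joining every vertex of~$U$ to every vertex of~$W$ such that
their two values have sum~$\sigma_u+\sigma_v$.
For large~$N$, this adds at most~$4N^2/|\Lambda|<n^2/|\Lambda|$ edges.
The graph~$G^+[U\cup W]$ is a disjoint union of complete bipartite graphs.
In particular, it has no triangle and no induced path on four vertices.

\begin{claim}\label{claim:plus}
  The graph~$G^+$ has no induced~$H$.
\end{claim}
\begin{proof}
  Suppose that it has one, and give its vertices the same names as in~$H$.
  Each~$c_i$ has three pairwise non-adjacent neighbors, whereas the neighborhood of a vertex
  of~$L_{k,j}$ is a union of two cliques. So every~$c_i$ lies in~$B\cup U\cup W$.
  At most two of them lie in~$U\cup W$, so at least three lie in~$B$.
  The vertices of the paths~$P_i$ have degree at most~$2$ in~$H$, and hence are not in~$B$.

  Each~$P_i$ is thus contained in a component of~$G^+-B$.
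  As it has at least four vertices, it is not contained in~$U\cup W$.
  So it lies in~$\bigcup_jL_{k,j}$ for some~$k=k(i)$.
  Its first vertex is adjacent to~$c_i$, which forces this vertex to be in~$L_{k,1}$ and~$c_i$
  to be in~$B_k$. Since~$c_iP_i$ is an induced path, the $j$-th vertex of~$P_i$ lies
  in~$L_{k,j}$. It follows that~$k(i)\geq i$.
  The first vertices of distinct paths are not adjacent, so~$i\mapsto k(i)$ is injective.
  Hence~$c_i\in B_i$ for every~$i$.

  The vertex~$u$ is adjacent to~$c_1$ and~$c_4$ but not to~$c_5$, so~$u\in U$.
  Similarly, $v\in W$. The states of~$u,v,c_1,c_2,c_3$ then form a solution, in which~$c_i$ has
  value~$\sigma_{c_i}$. So the values of~$u$ and~$v$ have sum~$\sigma_u+\sigma_v$.
  This makes~$uv$ an edge of~$G^+$, a contradiction.
\end{proof}

\begin{claim}\label{claim:chordal far}
  The graph~$G$ is $p/74^2$-far from~$\free{C_4}\cap\free{H}$.
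\end{claim}
\begin{proof}
  Let~$G'$ differ from~$G$ in fewer than~$pN^2$ pairs.
  Choose one vertex in each part, and name it after the corresponding vertex of~$H$.
  In the parts of~$F$, we choose uniformly among the vertices whose states are given by the
  sample of~$\mu_a$. In the other parts, we choose uniformly and independently.
  With probability at least~$p$, these vertices induce a copy of~$H$ in~$G$.

  Apart from~$uv$, $c_1c_2$, $c_1c_3$ and~$c_2c_3$, each pair of chosen vertices equals a given
  pair of~$G$ with probability at most~$N^{-2}$.
  So there is an outcome in which they induce a copy of~$H$ in~$G$ and~$G'$ agrees with~$G$ on
  all their pairs, except possibly these four.
  If~$uv\in E(G')$, then~$uc_4c_5v$ is an induced~$C_4$ of~$G'$.
  If~$uv\notin E(G')$ and~$c_ic_j\notin E(G')$ for some~$i<j\leq3$, then~$uc_ivc_j$ is an
  induced~$C_4$ of~$G'$.
  In the remaining case, the chosen vertices induce~$H$ in~$G'$.
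\end{proof}

Take~$m=\lfloor c\sqrt{\ln(1/\epsilon)}\rfloor$ with~$c$ small enough that~$p/74^2\geq\epsilon$.
By the two claims, $G$ is $\epsilon$-far from~$\free{C_4}\cap\free{H}$ and
$2^{-2^m}$-close to \free{H}. This is the second statement of the theorem, after decreasing~$c$.

In particular, $G$ is $\epsilon$-far from the class of chordal graphs with no induced~$H$.
A random set~$X$ of~$q$ vertices contains an edge of~$E(G^+)\setminus E(G)$ with probability at
most~$q^2/2^{2^m}$. If it contains none, then~$G[X]=G^+[X]$ is chordal and has no induced~$H$.
So this class is very hard to test.
\qed

\end{document}
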